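\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\title{Degrees of unirational parametrizations \\ of surfaces over arithmetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator \Br {Br}
\DeclareMathOperator \Pic {Pic}
\DeclareMathOperator \Nm {Nm}
\DeclareMathOperator \Gal {Gal}
\newcommand \A {\mathbb A}
\newcommand \F {\mathbb F}
\newcommand \Q {\mathbb Q}
\newcommand \Z {\mathbb Z}
\renewcommand \P {\mathbb P}
\renewcommand \O {\mathcal O}

\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{maincor*}{Corollary}
\newtheorem*{compl*}{Complement}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand \labelenumi {(\alph{enumi})}

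\begin{document}
\maketitle

\begin{abstract}
We study the degrees of dominant rational maps from the plane to a geometrically rational surface. We show that over any number field, these degrees can be made to agree with any semigroup of even integers, up to any given bound. As a corollary, the degree of unirationality of unirational surfaces is unbounded. It is also unbounded over $p$-adic fields and finite fields of characteristic $p$, for every odd $p$.
\end{abstract}

\section*{Introduction}

A unirational complex surface is rational, but over a non-closed field $k$ there is a wide gap between the two notions. Let $X$ be a smooth, projective, geometrically rational surface over $k$. A \emph{parametrization} of $X$ is a dominant rational map $\P^2 \dashrightarrow X$ defined over $k$. If there is one, then the gap is measured by the least degree of a parametrization, called the \emph{degree of unirationality}.

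The classical constructions give small degrees. Manin \cite[\S29]{manin} found parametrizations of degree 2, 6, and 24 for del Pezzo surfaces of degree 4, 3, and 2 with a sufficiently general rational point. In the other direction, he showed that the degree of any parametrization annihilates
\begin{equation} \label{manin} \tag{$*$}
H^1(k', \Pic X_{\bar k})
\end{equation}
for every finite extension $k'$ of $k$. But by the classification of minimal surfaces \cite{isk79}, the exponents of these groups are bounded, and for a conic bundle they divide 2. This leaves open whether the degree of unirationality of surfaces over a field like $\Q$ is bounded.

In this paper we show that it is not, and that the degrees of parametrizations are in fact very flexible.

\begin{mainthm*}
Let $k$ be a number field, let $\Lambda$ be a non-empty set of positive even integers that is closed under addition, and let $D$ be a positive integer.

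There is a unirational conic bundle $X \to \P^1$ over $k$ such that a positive integer $M \le D$ is the degree of a parametrization of $X$ if and only if $M \in \Lambda$.
\end{mainthm*}

Taking $\Lambda = \{N, N+2, N+4, \dotsc\}$, we find that the least degree is not controlled by \eqref{manin}, nor by any other invariant that works through divisibility:

\begin{maincor*}
Over any number field, and for any even $N \ge 2$, there is a geometrically rational surface whose degree of unirationality is $N$, although the greatest common divisor of the degrees of its parametrizations is $2$.
\end{maincor*}

The proof goes through finite and local fields, where it gives the following.

\begin{compl*} \
\begin{enumerate}
\item Let $p$ be an odd prime, and let $k$ be a finite extension of $\F_p$ or $\Q_p$. Every even $N \ge 2$ is the degree of unirationality of a conic bundle over $\P^1_k$.
\item Let $\Lambda$ be a non-empty set of positive even integers, assumed only to be closed under taking multiples. The conclusion of the Main Theorem holds over every finite field whose characteristic is large enough in terms of $\Lambda$ and $D$.
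\end{enumerate}
\end{compl*}

A conic bundle is usually parametrized by finding a rational multisection. The main difficulty in bounding the degree from below is that a parametrization of small degree does not obviously yield a multisection of small degree: the image of a line can be arbitrarily complicated. We prove an inequality of Noether--Fano type which shows that it does yield a base change $\P^1 \to \P^1$ of small degree after which only a few singular fibers survive. Over a finite field, we use the Chebotarev density theorem to place the singular fibers so that some chosen base changes remove all of them, while those of unwanted degree leave many. Then we lift to characteristic zero.

For birational maps, our inequality reduces to Iskovskikh's theorem that a relatively minimal conic bundle with at least eight singular fibers is irrational \cite{isk67}; see Sarkisov \cite{sarkisov} for higher dimensions. Splitting Brauer classes by a rational base change is also a well-established technique, used for example by Mestre \cite{mestre}, and over finite fields by Boughattas \cite{boughattas}.

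Most work since Manin's has concerned existence and upper bounds. Knecht \cite{knecht} studied the degrees of parametrizations of cubic and quartic del Pezzo surfaces over finite fields. Koll\'ar and Mella \cite{km} showed that in characteristic $\ne 2$, conic bundles with seven singular fibers are unirational, and have a rational multisection of degree 8 if $|k| \ge 53$. Over local fields, conic bundles with a rational point are unirational by work of Yanchevski\u\i\ \cite{yan} and Koll\'ar \cite{kollar}. Over $\mathbb R$, Hassett, Takagi, and Tanimoto \cite{htt} constructed parametrizations of degree 2, and the Complement shows that no such bound holds over $\Q_p$ for odd $p$. In a related direction, Diller, Ji, and Riedl \cite{djr} proved non-existence of rational multisections of degree 2 for certain conic bundles over the plane.

We do not settle whether every conic bundle with a rational point is unirational. Our examples have very many singular fibers, and it would be interesting to know whether the degree of unirationality stays bounded over $\Q$ when that number is fixed. It would also be interesting to know which odd degrees occur.

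In \S\ref{sec:review} we review conic bundles and their Brauer classes. In \S\S\ref{sec:nf}--\ref{sec:example} we prove the inequality and illustrate it with an example. In \S\S\ref{sec:covers}--\ref{sec:finite} we choose the base changes and construct the surfaces over finite fields. In \S\ref{sec:lift} we pass to local fields and number fields.

\subsection*{Conventions}
All ground fields are perfect and of characteristic $\ne 2$. The degree of a dominant map is the degree of the extension of function fields, and we allow inseparable maps. If $\kappa$ is a finite field, then $\kappa_e$ denotes its extension of degree $e$.

\section{Conic bundles and Brauer classes}
\label{sec:review}

We recall some standard facts, for which see \cite[\S11.3]{cts} or \cite[\S1]{km}.

Let $\alpha = (A,B) \in \Br k(z)$ be the class of a quaternion algebra. At each closed point $x \in \P^1$ it has a residue in $k(x)^\times/k(x)^{\times 2}$. If $A$ is a unit at $x$ and $B$ has order $r$, then the residue is the class of $A(x)^r$. We say that $\alpha$ is \emph{ramified} at $x$ if the residue is non-trivial, and set
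\[ \delta(\alpha) = \sum_{x \text{ ramified}} [k(x):k]. \]
This number can only decrease when $k$ is extended.

There is a smooth projective surface $X_\alpha \to \P^1$ whose generic fiber is the conic $x_0^2 - A x_1^2 = B x_2^2$ and which has exactly $\delta(\alpha)$ singular geometric fibers. Each of them is a union $E + E'$ of two $(-1)$-curves meeting in one point, and some element of $\Gal(\bar k/k)$ interchanges $E$ and $E'$. The surface $X_\alpha$ is geometrically rational, and if $\alpha = 0$ then it is rational over $k$.

For a non-constant $g \in k(t)$, we write $g^*\alpha \in \Br k(t)$ for the class obtained by substituting $z = g(t)$.

\begin{lem} \label{stein} \
\begin{enumerate}
\item If $g^*\alpha = 0$, then every positive multiple of $\deg g$ is the degree of a parametrization of $X_\alpha$.
\item If $X_\alpha$ has a parametrization of degree $M$, then there are a function $g \in k(t)$ of degree $m$ and a parametrization of $X_{g^*\alpha}$ of degree $n$, with $M = mn$, such that the composition $\P^2 \dashrightarrow X_{g^*\alpha} \to \P^1$ has geometrically integral generic fiber.
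\end{enumerate}
\end{lem}
\begin{proof}
(a) The surface $X_{g^*\alpha}$ is rational and maps to $X_\alpha$ with degree $\deg g$, and the plane has rational self-maps of every degree.

(b) By the generalized L\"uroth theorem \cite[Ch.~1]{schinzel}, the algebraic closure of $k(z)$ in $k(\P^2)$ has the form $k(t)$. Write $z = g(t)$. The compositum of $k(t)$ and $k(X_\alpha)$ is the function field of $X_{g^*\alpha}$, and has degree $m = \deg g$ over $k(X_\alpha)$. Because $k$ is perfect and $k(t)$ has transcendence degree 1 and is algebraically closed in $k(\P^2)$, the extension $k(\P^2)/k(t)$ is separable \cite[Lem.~7.2]{badescu}, hence regular.
\end{proof}

\section{A Noether--Fano inequality}
\label{sec:nf}

\begin{thm} \label{nf}
Let $\phi\colon \P^2 \dashrightarrow X_\alpha$ be a parametrization of degree $n$, and suppose that the composition $\psi\colon \P^2 \dashrightarrow \P^1$ has geometrically integral generic fiber. Then $\delta(\alpha) < 8n$.
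\end{thm}

Together with Lemma \ref{stein}(b), this gives the statement that we will use later:

\begin{cor} \label{nf_cor}
If $X_\alpha$ has a parametrization of degree $M$, then we can write $M = mn$ and find $g \in k(t)$ of degree $m$ with $\delta(g^*\alpha) < 8n$. \qed
\end{cor}

The idea is to pull the pencil $\psi$ back along its own restriction to a general line. The line then becomes a section, which must pick one half of every singular fiber, and the Hodge index theorem limits how often a section can do so.

\begin{proof}[Proof of Theorem \ref{nf}]
We work over $\bar k$, and write $\delta = \delta(\alpha)$. Call a point of $\P^1$ \emph{special} if the fiber of $X_\alpha$ over it is singular. Let $Y \to \P^2$ be a sequence of blow-ups such that $\phi$ becomes a morphism and all components of the special fibers of $\psi\colon Y \to \P^1$ are smooth. Let $H \in \Pic Y$ be the pullback of the class of a line.

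For a singular fiber $E + E'$ of $X_\alpha$, consider the divisor $V = \phi^*(E - E')$. The class $\phi_* H$ is Galois-invariant, so it has the same degree on $E$ and $E'$. Thus
\begin{equation} \label{V}
V \cdot H = 0 \qquad \text{and} \qquad V^2 = -4n.
\end{equation}

\paragraph{Step 1:} Construct a fibered surface $S$ with a section $P$. \medskip

Let $\ell \subset Y$ be a general line, and let $a \ge 1$ be the degree of $\gamma = \psi|_\ell \colon \ell \to \P^1$. Let $T \subset \ell$ be the set of points lying over special points. Each $v \in T$ lies on a single component $C_v$ of a special fiber, and $\ell$ meets $C_v$ transversely. Thus the multiplicity $e_v$ of $C_v$ in its fiber is also the ramification index of $\gamma$ at $v$, and
\begin{equation} \label{sum_e}
\sum_{v \in T} e_v = a\delta.
\end{equation}

The fiber product $S_0 = Y \times_{\P^1} \ell$ is a divisor in the smooth threefold $Y \times \ell$. It is integral, being flat over $\ell$ with integral generic fiber. The diagonal copy of $\ell$ is a section of $S_0 \to \ell$. Because $\psi$ is generically smooth, $S_0$ is smooth at the generic point of this section.

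Blow up $Y \times \ell$ along the disjoint smooth curves $C_v \times \{v\}$ for which $e_v \ge 2$, and let $S_1$ be the proper transform of $S_0$. Let $S$ be the minimal resolution of the normalization of $S_1$, and let $P \subset S$ be the proper transform of the section.

\paragraph{Step 2:} Show that
\begin{equation} \label{P2}
P^2 \ge 3 - 2a + \sum_{v \in T} (e_v - 1).
\end{equation}

The class of $S_0$ is $\psi^*\O(1) \boxtimes \gamma^*\O(1)$, so by adjunction the degree of $\omega_{S_0}$ on the section is $(-3 + a) + (-2 + a) = 2a - 5$.

Near $C_v \times \{v\}$, the equation of $S_0$ has the form
\[ (\text{unit}) \cdot y^{e_v} - (\text{unit}) \cdot s^{e_v}, \]
where $y$ is a local equation of $C_v$ and $s$ is a coordinate on $\ell$ at $v$. So $S_0$ has multiplicity $e_v$ along this curve, and blowing it up subtracts $e_v - 1$ times the exceptional divisor from the dualizing sheaf. The section meets each exceptional divisor once. Thus the degree of $\omega_{S_1}$ on the section is $2a - 5 - \sum (e_v - 1)$.

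Finally, $K_S$ is the pullback of $\omega_{S_1}$ minus an effective divisor lying over the singular locus of $S_1$. Indeed, the conductor of the normalization is effective, and the canonical class of a minimal resolution is relatively nef, so the negativity lemma applies. This effective divisor does not contain $P$, so
\[ K_S \cdot P \le 2a - 5 - \sum (e_v - 1). \]
Since $P^2 = -2 - K_S \cdot P$, we get \eqref{P2}.

\paragraph{Step 3:} Apply the Hodge index theorem. \medskip

Let $F$ be the class of a fiber of $S \to \ell$, and continue to write $H$ for its pullback to $S$. We have $H^2 = H \cdot F = a$ and $H \cdot P = 1$. Thus the class $\xi = \frac1a H - P$ satisfies
\[ \xi \cdot F = 0 \qquad \text{and} \qquad \xi^2 = P^2 - \tfrac1a. \]

Let $T_1 \subset T$ be the set of points with $e_v = 1$. For $v \in T_1$, the map $S \to Y$ is \'etale near the fiber over $v$, and identifies that fiber with a special fiber $\phi^*E + \phi^*E'$ of $Y$. Let $V_v$ be the copy of $\phi^*E - \phi^*E'$ that is supported there. By \eqref{V} we have $V_v \cdot H = 0$ and $V_v^2 = -4n$. The section $P$ meets the whole fiber with multiplicity 1, so it meets exactly one of the two halves, and $V_v \cdot \xi = \pm 1$.

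The classes $V_v$ are orthogonal to one another and to $F$. The intersection form is negative semi-definite on $F^\perp$, so
\[ 0 \ge \Bigl(\xi + \sum_{v \in T_1} \frac{\xi \cdot V_v}{4n}\, V_v\Bigr)^2 = P^2 - \frac1a + \frac{|T_1|}{4n}. \]
If $e_v \ge 2$ then $e_v - 1 \ge e_v/4n$. So \eqref{sum_e} and \eqref{P2} give
\[ 0 \ge 3 - 2a - \frac1a + \frac{a\delta}{4n} > -2a + \frac{a\delta}{4n}, \]
and therefore $\delta < 8n$.
\end{proof}

\section{An example}
\label{sec:example}

We pause for an example that shows how Corollary \ref{nf_cor} is used, and what can go wrong in lifting to characteristic zero. Nothing later depends on it.

\subsection*{Over $\F_p$}
Let $p$ be an odd prime, let $c$ be a quadratic non-residue, and consider the surface
\begin{equation} \label{chatelet}
x^2 - c y^2 = z^p - z
\end{equation}
over $\F_p$. Its class $\alpha = (c, z^p - z)$ is ramified at all $p+1$ rational points of the line. If $g \in \F_p(t)$ has degree $m$, then it takes rational points to rational points, so $g^*\alpha$ is ramified at every rational point where the ramification index of $g$ is odd. By Riemann--Hurwitz, applied to the separable part of $g$, at most $2m-2$ points have even index. Thus a parametrization of degree $M = mn$ as in Corollary \ref{nf_cor} satisfies
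\[ p + 3 - 2m \le \delta(g^*\alpha) < 8n. \]
Since $8n + 2m \le 8M + 2$, we conclude that $M > (p+1)/8$.

\subsection*{Over $\Q_p$}
The same equation over $\Q_p$ has a parametrization of degree 2. Take
\[ g(t) = \frac{p^2}{t^2 - c}. \]
It has a double zero, and the points lying over $\infty$ and over the $(p-1)$st roots of unity all have residue field $\Q_p(\sqrt c)$. So $g^*\alpha$ is unramified, hence constant, and evaluating at $t=0$ we see that it vanishes.

What has happened is that $g$ degenerates mod $p$ into two maps of degree 1, defined only over $\F_{p^2}$, where $c$ is a square. Our construction over finite fields will therefore have to withstand extensions of the constants.

\section{Covers of the line}
\label{sec:covers}

Let $k$ be a field, and let $N_1, \dotsc, N_s$ be positive even integers. Put
\[ G = \mathfrak S_{N_1} \times \dotsb \times \mathfrak S_{N_s} \times \langle \iota \rangle, \]
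where $\iota$ has order 2. Let $\sigma_i \in \mathfrak S_{N_i}$ be a permutation of cycle type $(2, N_i - 2)$, or the transposition if $N_i = 2$, and put
\[ \tau = (\sigma_1, \dotsc, \sigma_s, \iota). \]
We will use two properties of $\sigma_i$: its cycles all have even length, and it lies in every non-trivial normal subgroup of $\mathfrak S_{N_i}$.

\begin{defn}
A \emph{covering datum} of type $(N_1, \dotsc, N_s)$ consists of separable functions $f_i \in k(u)$ of degree $N_i$ and a polynomial $A \in k[z]$ with the following property. The field $W$ obtained from $k(z)$ by adjoining $\sqrt A$ and all solutions of the equations $f_i(u) = z$ has Galois group $G$, and so does $W\bar k$ over $\bar k(z)$. Here $\mathfrak S_{N_i}$ permutes the solutions of the $i$th equation, and $\iota$ changes the sign of $\sqrt A$.

We say that a subgroup $U \subset G$ has \emph{genus zero} if its fixed field in $W \bar k$ does. Given a set $\Lambda$ of positive integers that is closed under taking multiples, we say that the datum is \emph{adapted to $\Lambda$} if every subgroup of genus zero either contains $\tau$ or has index in $\Lambda$.
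\end{defn}

\begin{prop} \label{data}
Let $\kappa$ be a finite field of odd characteristic $p$.
\begin{enumerate}
\item For every even $N \ge 2$, there is a covering datum over $\kappa$ of type $(N)$ that is adapted to $\{N, N+1, N+2, \dotsc\}$.
\item If $p$ is large enough in terms of $N_1, \dotsc, N_s$, then there is a covering datum over $\kappa$ of type $(N_1, \dotsc, N_s)$ that is adapted to every $\Lambda$ containing all the $N_i$.
\end{enumerate}
\end{prop}
\begin{proof}
In both cases we will find functions $f_i$ whose joint geometric monodromy group is $\prod \mathfrak S_{N_i}$. Having done so, we let $A$ be an irreducible polynomial of even degree $\ge 4$ whose roots are not branch points of any $f_i$. The inertia group at each root of $A$ is $\langle \iota \rangle$, so we get a covering datum.

Moreover, every subgroup $U$ of genus zero contains $\iota$. Otherwise the central element $\iota$ acts on $G/U$ without fixed points, so if $\mu = [G:U]$ then the roots of $A$ contribute at least $4 \cdot \mu/2$ to the degree of the ramification divisor. But this degree is $2\mu - 2$. \medskip

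(a) If $N = 2$, take $f = u^2$. Otherwise take
\[ f = \frac{u^2 R(u)}{u-1}, \]
with $R$ irreducible of degree $N-2$. This has a simple pole at 1, and its only other pole is $\infty$. Suppose that $f = f' \circ f''$ over $\bar\kappa$, with $\deg f'' > 1$. Then $f''$ is unramified at 1, so the fiber of $f''$ through 1 contains another point, which must be $\infty$. Thus $f'$ has only one pole, which is simple, and $\deg f' = 1$. By L\"uroth's theorem, the geometric monodromy group of $f$ is therefore primitive. The inertia over $0$ is a transposition, so the group is $\mathfrak S_N$.

Now let $U$ have genus zero and index less than $N$. Then $\mathfrak S_N$ cannot act faithfully on $G/U$, so $U$ contains a non-trivial normal subgroup of $\mathfrak S_N$. Thus it contains $\sigma_1$, and hence $\tau$. \medskip

(b) We take each $f_i$ to have $2N_i - 2$ distinct branch points, with no branch point shared by two of them. In characteristic zero this is a non-empty open condition on the coefficients, by the Riemann existence theorem. So it can be satisfied over $\Q$, and hence over $\F_p$ for large $p$. The inertia group at each branch point is generated by a transposition in a single factor. A transitive group generated by transpositions is the full symmetric group, so the joint geometric monodromy group is $\prod \mathfrak S_{N_i}$.

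Let $U$ have genus zero and index $\mu$, and let $\nu_i$ be the number of transpositions in $\mathfrak S_{N_i}$ that do not lie in $U$. Any transposition in $\mathfrak S_{N_i}$ moves $\mu \nu_i / \binom{N_i}2$ points of $G/U$. So Riemann--Hurwitz gives
\[ 2\mu - 2 = \sum_i (2N_i - 2) \cdot \frac{\mu \nu_i}{N_i(N_i-1)} = 2\mu \sum_i \frac{\nu_i}{N_i}, \]
and in particular $\sum \nu_i/N_i < 1$.

The transpositions of $\mathfrak S_{N_i}$ that do lie in $U$ define an equivalence relation on $\{1, \dotsc, N_i\}$. If $\nu_i > 0$ then there are at least two classes, so $\nu_i \ge N_i - 1 \ge N_i/2$, and $\nu_i = N_i - 1$ only if the classes have sizes 1 and $N_i - 1$. Thus there are two possibilities. Either every $\nu_i$ vanishes, and $U = G$. Or exactly one $\nu_i$ is non-zero, and it equals $N_i - 1$. In the second case $U$ contains all the other factors of $G$ together with a point stabilizer in $\mathfrak S_{N_i}$, which is a maximal subgroup, so $\mu = N_i$.
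\end{proof}

\section{Surfaces over finite fields}
\label{sec:finite}

Given a covering datum over any field $k$, and a non-zero element $h$ of the fixed field $W^\tau$, we put
\[ \alpha_h = \bigl(A,\ \Nm_{W^\tau/k(z)}(h)\bigr) \in \Br k(z). \]
Our surfaces will be of the form $X_{\alpha_h}$. First we check that they have the desired parametrizations.

\begin{lem} \label{split}
We have $f_i^* \alpha_h = 0$ for all $i$.
\end{lem}
\begin{proof}
Let $L = k(u)$, regarded as an extension of $k(z)$ via $f_i$, and write $W^\tau \otimes_{k(z)} L$ as a product of fields $L_j$. Each $L_j$ is isomorphic to the subfield of $W$ generated over $W^\tau$ by one solution of $f_i(u) = z$. Because the cycles of $\sigma_i$ have even length, only even powers of $\tau$ can fix that solution, and these fix $\sqrt A$. So $L_j$ contains a square root of $A$. It follows that
\[ \Nm_{W^\tau/k(z)}(h) = \prod_j \Nm_{L_j/L}(h) \]
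is a norm from $L(\sqrt A)$, so the quaternion algebra splits over $L$.
\end{proof}

Next we choose $h$ so that they have no others of small degree.

\begin{prop} \label{cheb}
Fix a covering datum over a finite field $\kappa$, adapted to $\Lambda$, and a positive integer $D$. There is a non-zero $h \in W^\tau$ such that
\[ \delta(g^*\alpha_h) \ge 8D \]
for every $d \le (D!)^2$ and every non-constant $g \in \kappa_d(t)$ with $\deg g \le D$ and $\deg g \notin \Lambda$.
\end{prop}
\begin{proof}
For $e \ge 1$, let $Z_e$ be the finite set of closed points of $\A^1_\kappa$ of degree $e$ that are unramified in $W$ and whose Frobenius class in $G$ is that of $\tau$. Over each $x \in Z_e$ there is a place of $W$ with decomposition group $\langle \tau \rangle$, and its restriction to $W^\tau$ has relative degree 1. By weak approximation, we can choose $h_e \in W^\tau$ to have valuation 1 at these restrictions, and 0 at all other places over $Z_e$. Then $\Nm(h_e)$ has a simple zero at every $x \in Z_e$. Moreover $A(x)$ is a non-square in $\kappa(x)$, because $\tau$ moves $\sqrt A$.

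Only finitely many pairs $(d,g)$ appear in the statement. So it is enough to fix one, and to show that $\delta(g^* \alpha_{h_e})$ tends to infinity as $e$ runs through the multiples of some integer.

We may assume that $g$ is separable. Indeed, if $g(t) = g_0(t^{p^r})$ then $\deg g_0 \notin \Lambda$. And the substitution $t \mapsto t^{p^r}$ does not change $\delta$, because it is a bijection on closed points, preserves their residue fields, and has odd ramification indices.

Embed $\kappa(z)$ into $\kappa_d(t)$ via $g$, form a compositum of $W$ and $\bar\kappa(t)$, and let
\[ U = \Gal\bigl(W\bar\kappa(t) \,/\, \bar\kappa(t)\bigr) \subset G. \]
The fixed field of $U$ in $W\bar\kappa$ lies between $\bar\kappa(z)$ and $\bar\kappa(t)$. So $U$ has genus zero, and its index divides $\deg g$. Thus the index is not in $\Lambda$, and we conclude that $\tau \in U$.

Let $e$ be such that $\kappa_e$ contains the field of constants of $W\kappa_d(t)$. Then $W\kappa_e(t)$ is a Galois extension of $\kappa_e(t)$ with group $U$ and field of constants $\kappa_e$. Put $q = |\kappa|$. By the Chebotarev density theorem \cite[Prop.~6.4.8]{fj}, the number of $t_0 \in \kappa_e$ whose Frobenius class in $U$ is that of $\tau$ is at least
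\begin{equation} \label{count}
q^e/|G| - O(q^{e/2}),
\end{equation}
where the implied constant is independent of $e$. Discard those $t_0$ at which $g$ is ramified, and those for which $g(t_0)$ is infinite, or is a branch point of $W$, or does not generate $\kappa_e$ over $\kappa$. This removes only $O(q^{e/2})$ points.

Each remaining $t_0$ maps to a point $x \in Z_e$, with ramification index 1 and no extension of residue fields. So the residue of $g^*\alpha_{h_e}$ at $t_0$ is the non-square $A(x) \in \kappa_e$. Thus $\delta(g^*\alpha_{h_e})$ has a lower bound of the form \eqref{count}, which tends to infinity.
\end{proof}

\begin{proof}[Proof of the Complement for finite fields]
Let $h$ be as in Proposition \ref{cheb}, and let $X = X_{\alpha_h}$. By Lemmas \ref{split} and \ref{stein}(a), it has a parametrization of degree $N_i$ for each $i$. Conversely, given a parametrization of degree $M \le D$, Corollary \ref{nf_cor} provides a function $g \in \kappa(t)$ whose degree divides $M$, with $\delta(g^*\alpha_h) < 8D$. Thus $\deg g \in \Lambda$, and so $M \in \Lambda$.

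For part (a), use the datum of Proposition \ref{data}(a) and $D = N$. For part (b), increase $D$ if necessary so that $D \ge \min \Lambda$, let $N_1, \dotsc, N_s$ be the elements of $\Lambda$ up to $D$, and use the datum of Proposition \ref{data}(b).
\end{proof}

\section{Lifting to characteristic zero}
\label{sec:lift}

Let $k$ be a number field or a finite extension of $\Q_p$. Let $\O \subset k$ be the valuation ring of a finite place, with uniformizer $\pi$ and residue field $\kappa$ of odd characteristic $p$. The \emph{Gauss valuation} on $k(z)$ is the one with valuation ring $\O[z]_{(\pi)}$ and residue field $\kappa(z)$. In this section a bar over a function or Brauer class denotes its reduction.

We first show that a base change over $k$ degenerates into several base changes over a bounded extension of $\kappa$, none of which leaves more singular fibers than the original one.

\begin{prop} \label{reduce}
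Let $A$ and $B$ be units of $\O[z]_{(\pi)}$, let $\alpha = (A,B)$, and let $\bar\alpha = (\bar A, \bar B)$. Let $g \in k(t)$ have degree $m \ge 1$. Then there are an integer $d \le (m!)^2$ and non-constant functions $\bar g_1, \dotsc, \bar g_r \in \kappa_d(t)$ such that
\[ \sum_j \deg \bar g_j = m \qquad \text{and} \qquad \delta(\bar g_j^* \bar\alpha) \le \delta(g^*\alpha) \text{ for all } j. \]
\end{prop}
\begin{proof}
Extending $k$ can only decrease $\delta(g^*\alpha)$. So we complete $k$, and then adjoin the zeros and poles of $g$. The residue field becomes $\kappa_d$ for some $d \le (m!)^2$.

We use the following standard description of the preimages of the Gauss point \cite[\S9.1]{br}. Over $\mathbb C_p$, each extension of the Gauss valuation along $z = g(t)$ is the Gauss valuation for some coordinate $t_j$ on the $t$-line. The reduction $\bar g_j$ of $g$ in this coordinate is non-constant, and the degrees of the $\bar g_j$ add up to $m$.

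Because $\bar g_j$ has a zero and a pole, $g$ has a zero and a pole whose reductions in the coordinate $t_j$ are different. After a change of coordinate that preserves the valuation, we may assume that they are $t_j = 0$ and $t_j = \infty$. These points are defined over $k$, so $t_j$ is a constant multiple of a coordinate defined over $k$. Only the absolute value of the constant matters, so we may take it to be a fractional power of $\pi$. Thus after a totally ramified extension of $k$, all the $t_j$ are defined over $k$, and all the $\bar g_j$ are defined over $\kappa_d$.

Fix $j$, and consider the model $\P^1_\O$ with coordinate $t_j$, where $\O$ now denotes the valuation ring of the extended field. Because $\bar g_j$ is non-constant, $A(g)$ and $B(g)$ are units at the generic point of the special fiber. So $g^*\alpha$ is unramified there, with reduction $\bar g_j^* \bar\alpha$. Let $x$ be a closed point of the special fiber, and suppose that no point of $\P^1_k$ at which $g^*\alpha$ ramifies specializes to $x$. Then $g^*\alpha$ is unramified at every height-one prime of the two-dimensional regular local ring at $x$. By purity \cite[\S3.7]{cts}, it lies in the Brauer group of that ring. Restricting to the special fiber, we see that $\bar g_j^* \bar\alpha$ is unramified at $x$.

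Thus every ramified point of $\bar g_j^* \bar\alpha$ is the specialization of a ramified point of $g^*\alpha$. The degree of a closed point does not increase under specialization, so the inequality follows.
\end{proof}

Next we lift the classes $\alpha_h$. An arbitrary lift of the equation of the surface would have no reason to be unirational, so we lift the whole construction.

\begin{prop} \label{lift}
Given a covering datum $(\bar f_i, \bar A)$ over $\kappa$, with field $\overline W$, and a non-zero $\bar h \in \overline W{}^\tau$, there are units $A, B \in \O[z]_{(\pi)}$ and functions $f_i \in k(u)$ of degree $N_i$ such that $\alpha = (A,B)$ reduces to $\alpha_{\bar h}$ and $f_i^*\alpha = 0$ for all $i$.
\end{prop}
\begin{proof}
Lift $\bar A$, and the numerator and denominator of each $\bar f_i$, to polynomials over $\O$ of the same degrees. Let $W$ be the resulting Galois extension of $k(z)$. Its degree is at most $|G|$. The equations that define it have unit leading coefficients and separable reductions. So if we extend the Gauss valuation to $W$, then their roots reduce bijectively to the roots of the reduced equations, and the residue field contains $\overline W$.

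Since $\overline W$ has degree $|G|$ over $\kappa(z)$, it follows that the Galois group of $W$ is $G$, that the valuation extends uniquely and without ramification, and that the residue field is $\overline W$ with its given action of $G$. The same argument applies over every finite extension of $k$, so we have a covering datum over $k$.

The valuation ring of $W^\tau$ is finite and \'etale over $\O[z]_{(\pi)}$, with residue field $\overline W{}^\tau$. Lift $\bar h$ to a unit $h$ of this ring, and let $B$ be its norm. Then $B$ reduces to the norm of $\bar h$, and $f_i^*\alpha = 0$ by Lemma \ref{split}.
\end{proof}

\begin{thm} \label{char0}
Let $\Lambda$ be a set of positive integers that is closed under addition, and suppose that there is a covering datum over $\kappa$ of type $(N_1, \dotsc, N_s)$ adapted to $\Lambda$. For every $D$ there is a conic bundle over $\P^1_k$ that has parametrizations of degrees $N_1, \dotsc, N_s$, and whose parametrizations of degree at most $D$ all have degree in $\Lambda$.
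\end{thm}
\begin{proof}
Choose $\bar h$ by Proposition \ref{cheb}, and lift $\alpha_{\bar h}$ to $\alpha$ by Proposition \ref{lift}. By Lemma \ref{stein}(a), the surface $X_\alpha$ has a parametrization of degree $N_i$ for each $i$.

Suppose that it has a parametrization of degree $M \le D$. By Corollary \ref{nf_cor}, there is a function $g \in k(t)$ of degree $m$ dividing $M$, with $\delta(g^*\alpha) < 8D$. The functions $\bar g_j$ of Proposition \ref{reduce} have degree at most $D$, are defined over $\kappa_d$ with $d \le (D!)^2$, and satisfy $\delta(\bar g_j^* \alpha_{\bar h}) < 8D$. By the choice of $\bar h$, their degrees lie in $\Lambda$. Hence so does their sum $m$, and so does its multiple $M$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Increase $D$ if necessary so that $D \ge \min \Lambda$, and let $N_1, \dotsc, N_s$ be the elements of $\Lambda$ up to $D$. Choose a place of $k$ whose residue characteristic is odd and large enough for Proposition \ref{data}(b), and apply Theorem \ref{char0}.
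\end{proof}

\begin{proof}[Proof of the Complement for $p$-adic fields]
Apply Theorem \ref{char0} to the datum of Proposition \ref{data}(a), with $\Lambda = \{N, N+1, N+2, \dotsc\}$ and $D = N$.
\end{proof}

\end{document}
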